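# Homotopical localization does not preserve simple connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer negatively Dror Farjoun's question whether every localization of a simply connected space is simply connected. For each $k\ge5$ we construct a space with fundamental group $A_k$ that is the localization of every one of its connected covers. A second construction gives counterexamples that are finite complexes of arbitrarily high connectivity, localized at an inclusion of finite complexes. In contrast, a localization of a sphere $S^n$, $n\ge2$, never has a nontrivial perfect fundamental group. This removes the simple connectivity hypothesis from Strom's characterization of localization at a set of primes.

## 1. Introduction

Let $f\colon A\to B$ be a map of pointed connected CW complexes. A space $Z$ is *$f$-local* if $\operatorname{map}(B,Z)\to\operatorname{map}(A,Z)$ is a weak equivalence. For connected $Z$ one may equivalently use pointed mapping spaces. The localization $X\to L_fX$ of Bousfield and Dror Farjoun is the universal map from $X$ to an $f$-local space [Fa]. The following basic question goes back to Dror Farjoun in the 1990s; see [Fa, Ta, Ca] for background.

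> **Question.** If $X$ is simply connected, is $L_fX$ simply connected?

**Previous results.** The answer is yes for homological localizations. It is also yes when $f$ is surjective on fundamental groups, which includes all nullifications; see [Bo, Fa, Ta]. Higher connectivity need not be preserved. Neisendorfer [Ne] found a localization that takes every connected cover of a 2-connected finite complex to the $p$-completion of that complex. These localizations are still simply connected.

In the category of groups, localization does not preserve perfect groups [RSV], and Ivanov and Kadantsev recently showed that it does not preserve nilpotent groups [IK]. Such examples give aspherical spaces and do not address the Question, because the trivial group is always local.

As far as I know, the Question has remained open. It appears as a hypothesis in Strom's theorem [St]: if $L_fS^N$ is *simply connected* and not contractible, and $L_f$ commutes with cofiber sequences of $(N-1)$-connected finite complexes, then on these complexes $L_f$ is localization at a set of primes.

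**New results.** Write $Y\langle n\rangle$ for the $n$-connected cover of $Y$.

**Theorem A.** *For every $k\ge5$ there are a connected space $Y$, with finite homotopy groups and $\pi_1Y\cong A_k$, and a map $f$ such that $Y\langle n\rangle\to Y$ is an $f$-localization for every $n\ge1$.*

So the universal cover of a local space need not be local, and a localization of a simply connected space need not be nilpotent. Every finite group embeds in the fundamental group of such a localization.

The failure persists under finiteness conditions on both $X$ and $f$.

**Theorem B.** *For every prime $\ell\ge5$ there is an inclusion of finite CW complexes $f\colon X\to Y$ such that $X$ is $(2\ell-5)$-connected and $\pi_1L_fX$ surjects onto $PSL_2(\mathbb F_{\ell^2})$.*

In both theorems $f$ is an isomorphism on $H_1$. No such example exists for a sphere.

**Theorem C.** *Let $n\ge2$. If $H_1(L_fS^n;\mathbb Z)=0$, then $L_fS^n$ is simply connected. This applies whenever $f$ is surjective on $H_1(-;\mathbb Z)$.*

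**Corollary D.** *If $N\ge2$ and $L_f$ commutes with cofiber sequences of $(N-1)$-connected finite complexes, then $L_fS^N$ is simply connected. Hence this hypothesis can be deleted from both main theorems of [St].*

I do not know whether $H_1(L_fS^n)$ can be nonzero.

Sections 2, 3 and 4 are independent, and each has its own notation. Sections 3 and 4 use **Whitehead's formula** [Wh]. For $x\in\Omega^nR$, the connecting map $\Omega R\to\Omega^nR$, $\gamma\mapsto\gamma\cdot x$, of the evaluation fibration $\operatorname{map}(S^n,R)\to R$ induces the Whitehead product $\zeta\mapsto\pm[x,\zeta]$ on homotopy groups in positive degrees. The sign depends only on the degrees.

## 2. A universal covering that is a localization

We construct a 2-completed classifying space $X$ whose self-maps are all either null or equivalences, together with an action of $A_k$ that has no homotopy fixed point. The space $Y$ will be the homotopy orbit space.

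### 2.1. Maps between classifying spaces

For a finite group $H$, the map $BH\to BH^\wedge_2$ is a mod 2 homology equivalence. Its target is local for mod 2 homology, and its homotopy groups are finite 2-groups [BK]. We use the following consequence of the work of Miller, Dwyer–Zabrodsky and Lannes; see [BL, Proposition 2.1].

**Fact.** *If $Q$ is a finite 2-group and $H$ is a finite group, then $\rho\mapsto B\rho$ is a bijection from $\operatorname{Hom}(Q,H)/\text{conjugacy}$ to $[BQ,BH^\wedge_2]$. The natural map*
$$BC_H(\rho Q)^\wedge_2\longrightarrow\operatorname{map}(BQ,BH^\wedge_2)_{B\rho}$$
*is an equivalence.*

The next lemma is standard.

**Lemma 2.1.** *Let $H,N$ be finite groups and $X=BN^\wedge_2$. The constant maps give an equivalence from $X$ to the space of those maps $BH\to X$ that are null on $BS$, where $S$ is a Sylow 2-subgroup of $H$.*

*Proof.* The simplicial $H$-set $E=(H/S)^{\bullet+1}$ is $S$-equivariantly contractible. So $E/S$ is contractible, and $E/H$ is mod 2 acyclic by transfer. The space $BH\simeq E_{hH}$ is the homotopy colimit, over the simplices $\sigma$ of $E/H$, of spaces $BH_\sigma$ with $H_\sigma$ subconjugate to $S$. By the Fact, the space in question is
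$$\operatorname{holim}_\sigma\operatorname{map}(BH_\sigma,X)_0\simeq\operatorname{holim}_\sigma X\simeq\operatorname{map}(E/H,X)\simeq X.\qquad\square$$

### 2.2. The groups

Fix $k\ge5$ and put $G=A_k$. Regard $V_0=\mathbb F_{2^{10}}$ as a vector space over $\mathbb F_4$, and let $\varphi(x)=x^2$. Let $W_0$ be the nonabelian group of order 55 generated by $\varphi^2$ and multiplication by the 11th roots of unity. It preserves the nondegenerate Hermitian form
$$h_0(x,y)=\operatorname{Tr}_{\mathbb F_{2^{10}}/\mathbb F_4}(xy^{32}).$$

Since 2 has order 10 modulo 11, $V_0$ is an irreducible $\mathbb F_2W_0$-module. Its endomorphism ring is the fixed field $\mathbb F_4$ of $\varphi^2$. Equivalently, $V_0$ is absolutely irreducible over $\mathbb F_4$ and is not isomorphic to its conjugate $\bar V_0$. The semilinear map $\varphi$ conjugates the values of $h_0$. It normalizes $W_0$ and represents the nontrivial element of $\operatorname{Out}(W_0)\cong\mathbb Z/2$, which therefore exchanges $V_0$ and $\bar V_0$.

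Put $W=W_0^k$ and $V=V_0^{\otimes k}$, with tensor products over $\mathbb F_4$, and give $V$ the product Hermitian form $h$. The action of $W$ on $V$ is faithful, because $W_0$ has trivial center. Also $V$ is absolutely irreducible and not isomorphic to $\bar V$. Thus $V$ is irreducible over $\mathbb F_2$, and $\operatorname{End}_{\mathbb F_2W}V=\mathbb F_4$.

Define
$$P=\{(v,c)\in V\times\mathbb F_4: c+\bar c=h(v,v)\},\qquad (v,c)(v',c')=(v+v',\,c+c'+h(v,v')).$$
This is an extraspecial 2-group, with center $C=\langle z\rangle$ for $z=(0,1)$ and quotient $P/C=V$. Its squaring map is $q(v)=h(v,v)$. Its commutator form is the nondegenerate form $h+\bar h$.

The group $W$, the scalars $\mathbb F_4^\times$, and the group $\Sigma_k$ permuting the tensor factors all act on $P$ through the coordinate $v$. The map $\varphi^{\otimes k}$ acts too, conjugating $c$.

Let $\tilde G$ be the preimage of $A_k\subset SO(k)$ in $\operatorname{Spin}(k)$. Set
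$$N=P\rtimes W,\qquad \Gamma=(N\rtimes\tilde G)/\langle(z,-1)\rangle,$$
where $\tilde G$ acts through $A_k$. Then $N$ is normal in $\Gamma$ with quotient $G$. (A gluing along a center is also used, in a different setting, in [IK].)

**Lemma 2.2.** *Every $\sigma\in GL_{\mathbb F_2}(V)$ that normalizes $W$ is induced by an automorphism of $\Gamma$ preserving $N$.*

*Proof.* The elements of $W$, of $\mathbb F_4^\times$ and of $\Sigma_k$, and the map $\varphi^{\otimes k}$, are so induced. Here $W$ acts by inner automorphisms, $\Sigma_k\subset O(k)$ acts on $\tilde G$ by conjugation, and the others act trivially on $\tilde G$. We show that these elements generate the normalizer.

The map $\sigma$ normalizes $\operatorname{End}_W V=\mathbb F_4$. After composing with $\varphi^{\otimes k}$ if necessary, it is $\mathbb F_4$-linear. Since $W_0$ is centerless and directly indecomposable, $\sigma$ permutes the $k$ factors of $W$, by the Krull–Remak–Schmidt theorem. After composing with a permutation, it normalizes each factor. The automorphism induced on a factor preserves the isomorphism class of $V_0$, so it is inner. After composing with an element of $W$, the map $\sigma$ centralizes $W$ and is a scalar. $\square$

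Let $A\cong A_4$ be the subgroup of $G$ moving the first four letters. Let $K\subset A$ be its Klein four-subgroup, and let $\Gamma_A\subset\Gamma$ be the preimage of $A$.

**Lemma 2.3.** *The surjection $\Gamma_A\to A$ does not split.*

*Proof.* Suppose it does. We have $\Gamma_A/P=W\rtimes A$ with $|W|$ prime to $|A|$. By Schur–Zassenhaus we may conjugate the splitting into $(P\rtimes\tilde A)/\langle(z,-1)\rangle$, where $\tilde A\subset\tilde G$ is the preimage of $A$.

This group is a central extension of $V\rtimes A$ by $\mathbb Z/2$. Its class is $\alpha+\beta$, where $\alpha$ is the class of $P\rtimes A$ and $\beta$ is inflated from the class of $\tilde A$. The splitting gives a section $s(a)=(c(a),a)$ of $V\rtimes A\to A$ with $s^*\alpha=s^*\beta$. The class $s^*\beta$ is nonzero on $K$, since the preimage of $K$ in $\tilde A$ is the quaternion group. We obtain a contradiction by showing that $s^*\alpha$ vanishes on $K$. That is, we show that $c|_K$ lifts to a crossed homomorphism $K\to P$.

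An orthonormal basis of $V_0$ gives an orthonormal tensor basis of $V$, which $A$ permutes. Write $V=\bigoplus_OV_O$, summing over the $K$-orbits $O$ in this basis. The preimages $P_O\subset P$ of the summands commute with each other. So it suffices to lift each component $c_O\colon K\to V_O$ to $P_O$. Whether this is possible depends only on the class of $c_O$ in $H^1(K;V_O)$.

- If $|O|=4$, this cohomology group is zero.
- If $O=\{e,e'\}$, Shapiro's lemma shows that every class is represented by a homomorphism $K\to\mathbb F_4(e+e')$. The form $h$ vanishes on this line, so $v\mapsto(v,0)$ is a homomorphism from the line to $P_O^K$. This gives a lift.
- If $O=\{e\}$, the first four tensor factors of $e$ are equal, so $A$ fixes $e$. Then $c_O$ is the restriction of a homomorphism from $A$ to the additive group $\mathbb F_4$, and is zero. $\square$

### 2.3. The spaces

The group $G$ acts on $E\Gamma/N\simeq BN$, and hence on its 2-completion. Put
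$$X=(E\Gamma/N)^\wedge_2\times EG,\qquad Y=X/G,$$
and let $\eta\colon X\to Y$ be the covering map.

**Lemma 2.4.** *The space $X$ is 2-connected. In particular, $\pi_1Y=G$.*

*Proof.* It suffices to show that $H^i(N;\mathbb F_2)=0$ for $i=1,2$. Since $|W|$ is odd, the spectral sequence of the central extension $C\to N\to V\rtimes W$ has $E_2=H^*(V)^W\otimes\mathbb F_2[\zeta]$.

We have $H^1(V)^W=0$, so an invariant quadratic form on $V$ is determined by its polarization. The invariant $\mathbb F_2$-bilinear forms are $\operatorname{Tr}_{\mathbb F_4/\mathbb F_2}(\lambda h)$ for $\lambda\in\mathbb F_4$. Such a form is alternating only if $\lambda\in\mathbb F_2$. Hence $H^2(V)^W=\{0,q\}$.

Finally, $d_2\zeta=q$ and $d_3\zeta^2=Sq^1q$. The latter is nonzero because $q$ is not a square and $E_2^{1,1}=0$. So nothing survives in total degrees 1 and 2. $\square$

**Lemma 2.5.** *Every self-map of $X$ is either null or homotopic to the map induced by an automorphism of $\Gamma$ preserving $N$. Moreover,*
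$$\operatorname{map}_*(X,X)_0\simeq *,\qquad \operatorname{map}(X,X)_{\mathrm{id}}\simeq K(\mathbb Z/2,1).$$
*No nontrivial deck transformation is homotopic to the identity.*

*Proof.* We have
$$\operatorname{map}(X,X)\simeq\operatorname{map}(BN,X)\simeq\operatorname{map}(BP,X)^{hW}.$$
By the Fact, the component of the inclusion in $\operatorname{map}(BP,X)$ is $BC_N(P)=BC$. Its homotopy fixed point space is again $K(\mathbb Z/2,1)$, since $|W|$ is odd. This identifies the identity component. It also shows that a self-map whose restriction to $BP$ is homotopic to the inclusion is homotopic to the identity.

An arbitrary self-map restricts to $B\rho$ for some $\rho\colon P\to N$. The image of $\rho$ lies in the normal Sylow subgroup $P$. For each $w\in W$, the homomorphism $\rho\circ w$ is $N$-conjugate to $\rho$. So $\ker\rho$ is a $W$-invariant normal subgroup of $P$, and must be $1$, $C$ or $P$. It is not $C$, because $P$ has no abelian subgroup of index 2.

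If the kernel is $P$, the self-map is null by Lemma 2.1. That lemma also gives $\operatorname{map}_*(X,X)_0\simeq*$.

Otherwise $\rho$ is an automorphism, and the induced map on $V$ normalizes $W$. By Lemma 2.2, after composing with the map induced by an automorphism of $\Gamma$, we may assume that $\rho$ is the identity on $V$. Such automorphisms of $P$ correspond to $\operatorname{Hom}(V,C)$. They are inner because the commutator form is nondegenerate. The self-map is now homotopic to the identity, by the first paragraph.

If the deck transformation $g$ is homotopic to the identity, then by the Fact $g$ acts on $V$ as an element of $W$. It then normalizes each factor of $W$, so $g=1$. $\square$

**Lemma 2.6.** *The space $\operatorname{map}_*(BG,Y)$ is contractible.*

*Proof.* We start with an observation. For a finite group $H$, a map $BA\to BH^\wedge_2$ restricts on $BK$ to some $B\rho$. The conjugacy class of $\rho\colon K\to H$ is invariant under the automorphisms of $K$ of order 3. So either $\rho$ is trivial, or it is injective and some element of $H$ of 3-power order normalizes $\rho(K)$ and acts nontrivially on it.

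Suppose that a map $BG\to Y$ is nontrivial on $\pi_1$. Since $G$ is finite and simple, it induces an automorphism, and so $Y\to BG$ has a homotopy section. Restricting to $A$ gives a section of $X_{hA}\to BA$. The map $B\Gamma_A\to X_{hA}$ is a mod 2 equivalence over $BA$. We therefore get a map $BA\to(B\Gamma_A)^\wedge_2$ lifting $BA\to BA^\wedge_2$.

The resulting $\rho\colon K\to\Gamma_A$ projects injectively to $A$. Since 9 does not divide $|\Gamma_A|$, the observation extends $\rho(K)$ to a subgroup isomorphic to $A_4$. This subgroup projects isomorphically to $A$, contradicting Lemma 2.3.

Thus $\operatorname{map}_*(BG,Y)\simeq\operatorname{map}_*(BG,X)$. Let $\psi\colon BG\to X$ be any map. As 3 does not divide $|N|$, the observation shows that $\psi$ is null on $B\langle g\rangle$ for every double transposition $g$. Every involution of $A_k$ is a product of disjoint double transpositions. Applying the Fact to the 2-group they generate, we see that $\psi$ is null on $B\langle g\rangle$ for every involution $g$.

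A Sylow 2-subgroup $S$ of $A_k$ is generated by involutions. Indeed, it is the semidirect product of the even part of $(\mathbb Z/2)^{\lfloor k/2\rfloor}$ with a Sylow 2-subgroup of $\Sigma_{\lfloor k/2\rfloor}$, and the latter is a product of iterated wreath products of $\mathbb Z/2$. So the homomorphism $S\to N$ representing $\psi|_{BS}$ is trivial. Lemma 2.1 completes the proof. $\square$

### 2.4. Proof of Theorem A

We first show that
$$\eta^*\colon\operatorname{map}(Y,Y)\simeq\operatorname{map}(X,Y)^{hG}\longrightarrow\operatorname{map}(X,Y)$$
is an equivalence. It suffices to check that every component $M$ of $\operatorname{map}(X,Y)$ is $G$-invariant and that $M^{hG}\to M$ is an equivalence. All maps $X\to Y$ lift to $X$, so Lemma 2.5 lists the components.

*The null component.* By Lemma 2.5, the constant maps give a $G$-map $Y\to M$ that is an equivalence, where $G$ acts trivially on $Y$. So $M^{hG}\to M$ is the evaluation $\operatorname{map}(BG,Y)\to Y$. This is an equivalence by Lemma 2.6.

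*The component of $\eta$.* The map $\operatorname{map}(X,X)\to\operatorname{map}(X,Y)$ is a $G$-covering, and the deck transformations of $X$ lie in distinct components. Hence $M\simeq\operatorname{map}(X,X)_{\mathrm{id}}\simeq K(\mathbb Z/2,1)$. The action of $G$ on $M$ fixes $\eta$, so the associated fibration over $BG$ has a section and is trivial. Thus $M^{hG}\simeq\operatorname{map}(BG,M)$. Evaluation is an equivalence because $\operatorname{Hom}(G,\mathbb Z/2)=0$.

*The other components.* An automorphism of $\Gamma$ preserving $N$ induces compatible self-equivalences of $X$ and $Y$. So every remaining component is obtained from that of $\eta$ by composing with a self-equivalence of $Y$. This operation commutes with the $G$-action.

This proves that $Y$ is $\eta$-local.

Now let $D$ be a finite abelian 2-group. The Fact gives
$$\operatorname{map}_*(\Sigma BD,Y)\simeq\Omega\operatorname{map}_*(BD,X)\simeq*.$$
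The bar filtration of $K(D,j+1)$ has quotients $\Sigma^iK(D,j)^{\wedge i}$ for $i\ge1$. By induction, $\operatorname{map}_*(K(D,j),Y)\simeq*$ for all $j\ge2$.

By Lemma 2.4, $Y\langle n\rangle\to X$ is a finite composite of fibrations with such fibers. A fibration whose connected fiber $F$ satisfies $\operatorname{map}_*(F,Y)\simeq *$ induces an equivalence on $\operatorname{map}(-,Y)$. This is Zabrodsky's lemma, used here as in [Ne]. So $Y$ is local with respect to each map $\eta_n\colon Y\langle n\rangle\to Y$.

Take $f=\bigvee_{n\ge1}\eta_n$. Then $Y$ is $f$-local and each $\eta_n$ is an $f$-equivalence. $\blacksquare$

## 3. Finite complexes

We will construct $f\colon X\to Y$, an $f$-local space $Z$, and a map $Y\to Z$ that is surjective on fundamental groups. That map factors through $L_fY\simeq L_fX$, so $\pi_1L_fX$ surjects onto $\pi_1Z$.

The construction has two stages. We first build $X\subset Y_1$ and a target $Z_1$ with rational higher homotopy groups. Every map $X\to Z_1$ has a unique extension to $Y_1$ that is trivial on $\pi_1$. A map of nonzero degree, in a sense defined below, has exactly $\ell-1$ other extensions. We then impose an $\ell$-primary condition that selects exactly one extension, according to the degree modulo $\ell$.

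### 3.1. The group

Put $G=PSL_2(\mathbb F_{\ell^2})$ and $m=2\ell-4$. Note that $m$ is even and at least 6.

**Lemma 3.1.** *We have $\tilde H_i(G;\mathbb Z_{(\ell)})=0$ for $i<m$, and $H_m(G;\mathbb Z_{(\ell)})\cong\mathbb Z/\ell$.*

*Proof.* This is a standard computation. The Sylow $\ell$-subgroup is the additive group of $\mathbb F_{\ell^2}$. As it is abelian, $H^*(G;\mathbb F_\ell)$ is the ring of invariants of its normalizer, which acts through the squares in $\mathbb F_{\ell^2}^\times$.

After extending scalars, the cohomology of the Sylow subgroup is $\Lambda(e_0,e_1)\otimes\mathbb F_{\ell^2}[b_0,b_1]$. Here $|e_i|=1$, $|b_i|=2$, and both have weight $-\ell^i$. A monomial with $r_i$ factors of index $i$ is invariant exactly when $(\ell^2-1)/2$ divides $r_0+\ell r_1$.

In degrees from 1 to $m$ we have $0<r_0+r_1\le\ell-1$. Invariance then forces $r_0+\ell r_1=(\ell^2-1)/2$, so $r_0=r_1=(\ell-1)/2$. The only such monomial of degree at most $m$ is $e_0e_1(b_0b_1)^{(\ell-3)/2}$, of degree $m$. The result follows by universal coefficients, since $\ell$ annihilates the reduced homology of the Sylow subgroup. $\square$

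Regard $G$ as a subgroup of $\operatorname{Aut}G$. Let $U$ be the augmentation kernel of the rational permutation module on the Sylow $\ell$-subgroups of $G$. It is an $\operatorname{Aut}G$-module. As a $G$-module it is faithful, and it is absolutely irreducible by 2-transitivity. No nontrivial automorphism acts as a scalar. So we may choose $0\ne u^0\in U$ such that

$$\alpha u^0\in\mathbb Qu^0,\ \ \alpha\in\operatorname{Aut}G\quad\Longrightarrow\quad\alpha=1.\tag{1}$$

Choose also a nontrivial irreducible $\mathbb QG$-module $U'\not\cong U$, a vector $v^0\in U'$ with trivial stabilizer, and an invariant positive definite quadratic form $\|\cdot\|^2$ on $U'$. Put $M=2|G|-2$. Define homogeneous polynomials on $\mathbb Q\oplus U'$, of degrees $M+2$ and $M$, by
$$F(d,v)=\prod_{g\in G}\|v-d\,gv^0\|^2,\qquad \chi(d,v)=\prod_{g\ne1}\frac{\|v-d\,gv^0\|^2}{\|v^0-gv^0\|^2}.$$

### 3.2. The complex $X$

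Put $N=M+4$, $(k_1,k_2,k_3)=(M+1,M,0)$, and $n_i=(N-k_i-1)m-1$. Each $n_i$ exceeds $m+1$. Let $J_k$ be the $k$th stage of the James construction on $S^m$. It has one cell in each dimension $0,m,\dots,km$, and $H^*(J_k;\mathbb Q)=\mathbb Q[a]/(a^{k+1})$. Consider
$$X'=J_N\cup\bigcup_{i=1}^3\big(J_{k_i}\times S^{m+1}_i\times S^{n_i}\big)\ \subset\ J_N\times\bigvee_{i=1}^3\big(S^{m+1}_i\times S^{n_i}\big).$$
Its cellular differentials vanish, and it has four cells of top dimension $Nm$.

Define $X$ by attaching a single $Nm$-cell to the $(Nm-1)$-skeleton of $X'$, along the sum of the four attaching maps. It is a finite $(m-1)$-connected complex. The identity of the skeleton extends to a map $X\to X'$ that has degree one on each of the four top cells.

Let $s_i,w_i\in H^*(X;\mathbb Q)$ be the classes coming from $S_i^{m+1}$ and $S^{n_i}$. After rescaling the $w_i$, we have:

- $H^m(X;\mathbb Q)$ has basis $a$, and $H^{m+1}(X;\mathbb Q)$ has basis $s_1,s_2,s_3$.
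- For $k\le M+1$, the class $a^ks_i$ vanishes exactly when $k>k_i$. The nonzero classes among these are linearly independent.
- $a^{k_i}s_iw_i=a^N\ne0$ for $i=1,2,3$.

Let $x_0\in\pi_mX$ be the inclusion of $J_1$, with $a(x_0)=1$. Let $x_i\in\pi_{m+1}X$ be the inclusion of $S^{m+1}_i$.

### 3.3. The target $Z_1$

A positively graded rational Lie algebra $\mathfrak l$ of finite type has a functorial realization $|\mathfrak l|$, namely the Sullivan realization of its cochain algebra [FHT]. It is a pointed simply connected rational space with $\pi_{i+1}|\mathfrak l|=\mathfrak l_i$. Whitehead products correspond to brackets up to sign.

Take
$$\mathfrak l=\mathbb Qt\ltimes U[t],\qquad \mathfrak l'=\mathbb Qt'\ltimes U'[t'].$$
Here $t$, $t'$ and $U$ have Lie degree $m$, and $U'$ has Lie degree $m-1$. The ideals $U[t]$ and $U'[t']$ are abelian, and $t,t'$ act on them by multiplication. The group $G$ acts on these Lie algebras, fixing $t$ and $t'$. Consider the pointed $G$-space
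$$R_0=|\mathfrak l|\times|\mathfrak l'|\times K(\mathbb Q,m)\times\prod_{i=1}^3K(\mathbb Q,n_i),$$
with trivial action on the last four factors.

Call the fundamental classes of these four factors $d,\omega_1,\omega_2,\omega_3$. The Hurewicz map of $R_0$ is an isomorphism in degrees $m$ and $m+1$. So the projections of the homotopy groups onto $U'$, $U$, $\mathbb Qt$ and $\mathbb Qt'$ define classes
$$v\in H^m(R_0;U'),\qquad u\in H^{m+1}(R_0;U),\qquad \tau,\tau'\in H^{m+1}(R_0;\mathbb Q).$$
They satisfy $g^*v=gv$ and $g^*u=gu$. Hence every coordinate of the $U$-valued class
$$\hat u=\sum_{g\in G}\chi(d,g^{-1}v)\,g^{-1}u$$
is $G$-invariant. The same holds for the coordinates of the classes

$$F(d,v),\qquad d\hat u,\qquad d\tau',\qquad d^{M+1}\tau\omega_1-d^N,\qquad \hat u\omega_2-d^Nu^0,\qquad \tau'\omega_3-d^N.\tag{2}$$

These coordinates therefore define a map from $(R_0)_{hG}$ to a finite product of rational Eilenberg–Mac Lane spaces. Let $Z_1$ be its homotopy fiber. (Invariant polynomials are used as $k$-invariants in a similar spirit in [CV].)

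We have $\pi_1Z_1=G$. Since $BG$ is rationally acyclic, the base point section $BG\to(R_0)_{hG}$ lifts to $Z_1$. So we may write $Z_1=R_{hG}$, where $R$ is a simply connected rational $G$-space with a fixed base point.

The kernel and cokernel of $\pi_*R\to\pi_*R_0$ are trivial $G$-modules. Writing $\bar\pi_i=\pi_iR/(\pi_iR)^G$, we get $\bar\pi_{*+1}=U[t]\oplus U'[t']$. The generators of these modules have Lie degree between 1 and $m$. Consequently

$$t\oplus t'\colon\ \bar\pi_{i+1}\longrightarrow\bar\pi_{i+m+1}\quad\text{is an isomorphism for every } i\ge1.\tag{3}$$

A pointed map $\phi\colon X\to Z_1$ lifts uniquely to $R$ and so gives a map to $R_0$. Define its *degree* $\delta=\delta(\phi)\in\mathbb Q$, and further coefficients, by
$$\phi^*d=\delta a,\qquad \phi^*\tau=\sum\tau_is_i,\qquad \phi^*\tau'=\sum\tau_i's_i,\qquad \phi^*u=\sum s_iu_i.$$
For $i=1,2,3$, the image of $x_i$ in $\pi_{m+1}R_0$ is then $\tau_it+u_i+\tau_i't'$.

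**Lemma 3.2.**

*(a) There is a map $\phi\colon X\to Z_1$ of degree 1.*

*(b) If $\delta(\phi)\ne0$, then $\tau_1\ne0$, $\tau_3'\ne0$ and $u_1=0$. Moreover $u_2\in\mathbb Q^\times\, g_\phi u^0$ for a unique $g_\phi\in G$.*

*Proof.* (a) There are projections from $X'$ to $S_1^{m+1}\vee S_2^{m+1}$ and to $J_N\vee S^{m+1}_3$. Map the first wedge to $|\mathfrak l|$ by $(t,u^0)$. Map the second to $|\mathfrak l'|$ by $t'$ on the sphere and by
$$J_N\xrightarrow{\ a\ }K(\mathbb Q,m)=|\mathbb Qv^0|\longrightarrow|\mathfrak l'|.$$
Together with the classes $a,w_1,w_2,w_3$, this defines a map $X\to R_0$. Under it,
$$d\mapsto a,\quad v\mapsto av^0,\quad \hat u\mapsto a^Ms_2u^0,\quad\tau\mapsto s_1,\quad\tau'\mapsto s_3,\quad\omega_i\mapsto w_i.$$
All the classes (2) pull back to zero, so the map lifts to $Z_1$.

(b) The classes (2) pull back to zero under $\phi$. Since $a^{M+2}\ne0$, the first gives $\phi^*v=\delta a\,gv^0$ for some $g\in G$. Hence
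$$\phi^*\hat u=\delta^Ma^M\,(s_1\,g^{-1}u_1+s_2\,g^{-1}u_2).$$
The second class now gives $u_1=0$, and the third gives $\tau_1'=\tau_2'=0$. Since $\delta^Na^N\ne0$, the last three give, respectively, $\tau_1\ne0$, $g^{-1}u_2\in\mathbb Q^\times u^0$ and $\tau_3'\ne0$. Uniqueness of $g$ follows from (1). $\square$

### 3.4. The space $Y_1$ and the extensions of $\phi$

Let $\Pi=G^{\ell-1}$, with projections $p_1,\dots,p_{\ell-1}$. Since $G$ is finite, simple and nonabelian, each nontrivial homomorphism $\Pi\to G$ is uniquely of the form $\alpha p_j$ with $\alpha\in\operatorname{Aut}G$.

Choose a nilpotent endomorphism $D$ of $U$ with kernel $\mathbb Qu^0$. The $\Pi$-modules $p_j^*U$ are absolutely irreducible and pairwise nonisomorphic. By Wedderburn's theorem, after clearing denominators, there are $\lambda_1,\lambda_2,\lambda_3\in\mathbb Z\Pi$ and an integer $\nu>0$ such that

- $(\lambda_1,\lambda_2,\lambda_3)$ acts as $(\nu,\nu D,0)$ on each $p_j^*U$;
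- $(\lambda_1,\lambda_2,\lambda_3)$ acts as $(0,0,\nu)$ on every other irreducible $\mathbb Q\Pi$-module.

Put
$$Y_0=X\vee B\Pi,\qquad \xi=\sum_{i=1}^3\lambda_ix_i\in\pi_{m+1}Y_0,\qquad Y_1=Y_0\cup_{S^{m+1}\vee B\Pi}\big(S^{m+1}\times B\Pi\big).$$
The attaching map is $\xi$ on the sphere and the inclusion on $B\Pi$. Then $\pi_1Y_1=\Pi$, and $X\to Y_1$ is a rational homology equivalence.

The homotopy fiber of $\operatorname{map}_*(Y_1,Z_1)\to\operatorname{map}_*(X,Z_1)$ over $\phi$ is a disjoint union of spaces $\mathcal E(\phi,\theta)$. These are indexed by the homomorphism $\theta\colon\Pi\to G$ induced on fundamental groups.

**Proposition 3.3.**

*(a) For the trivial homomorphism, $\mathcal E(\phi,1)$ is contractible for every $\phi$.*

*(b) If $\delta(\phi)\ne0$, then $\mathcal E(\phi,\alpha p_j)$ is contractible when $\alpha=g_\phi$, and is empty otherwise.*

*Proof.* (a) Pointed maps that are trivial on $\pi_1$ are the same as pointed maps to $R$. The simply connected rational space $R$ is local for rational homology equivalences.

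(b) Let $\Pi$ act on $R$ through the surjection $\theta=\alpha p_j$. We view the maps in question as lifts to $Z_1$ of $Y_1\to B\Pi\to BG$, and we extend $\phi$ in two steps.

*Extending over $Y_0$.* The space of extensions is the homotopy fiber $\mathcal F$ of $R^{h\Pi}\to R$. Since $\Pi$ is finite and $R$ is simply connected and rational, $R^{h\Pi}$ is simply connected with homotopy groups $(\pi_*R)^G$. So $\mathcal F$ is connected, and the map $\Omega R\to\mathcal F$ identifies $\pi_i\mathcal F$ with $\bar\pi_{i+1}$.

The space $\Omega R$ is a product of rational Eilenberg–Mac Lane spaces. Hence this map has a pointed homotopy section $\sigma\colon\mathcal F\to\Omega R$. We choose it to induce the inclusion of the $G$-invariant complement of $(\pi_*R)^G$.

*Extending over $Y_1$.* Let $s\colon B\Pi\to Z_1$ be the lift given by the fixed base point of $R$. Consider the extension over $Y_0$ determined by a loop $\gamma\in\Omega R$. Dragging the base point along $\gamma$ deforms it, through unpointed lifts and continuously in $\gamma$, to $(\gamma\cdot\phi)\vee s$. This deformation identifies their spaces of extensions over $Y_1$.

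The map $(\gamma\cdot\phi)\vee s$ sends $\xi$ to
$$\Xi(\gamma)=\sum_{i=1}^3\theta(\lambda_i)\,(\gamma\cdot\phi x_i)\in\Omega^{m+1}R,$$
where the sum denotes a fixed word in the loop multiplication. An extension over $S^{m+1}\times B\Pi$ is a lift of $\Xi(\gamma)$ through the first map of the fiber sequence
$$\Omega^{m+1}(R^{h\Pi})\longrightarrow\Omega^{m+1}R\longrightarrow\Omega^m\mathcal F.$$
Therefore $\mathcal E(\phi,\theta)$ is the homotopy fiber, over the base point, of the composite
$$\Psi\colon\ \mathcal F\xrightarrow{\ \sigma\ }\Omega R\xrightarrow{\ \Xi\ }\Omega^{m+1}R\longrightarrow\Omega^m\mathcal F .$$

*Computing $\Psi$.* By Whitehead's formula, the map induced on $\pi_r$ for $r\ge1$ is
$$\bar\pi_{r+1}\to\bar\pi_{r+m+1},\qquad\zeta\mapsto\pm\sum_i\theta(\lambda_i)[\phi x_i,\zeta].$$
The elements $\theta(\lambda_i)$ act on $U$ as $(\nu,\ \nu\alpha D\alpha^{-1},\ 0)$ and on $U'$ as $(0,0,\nu)$. So the induced map is
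$$\pm\nu(\tau_1+\tau_2\,\alpha D\alpha^{-1})\,t\quad\text{on }U[t],\qquad\qquad \pm\nu\,\tau_3'\,t'\quad\text{on }U'[t'].$$
It is an isomorphism by (3), because $\tau_1\ne0$, $\tau_3'\ne0$ and $D$ is nilpotent. Hence $\Psi$ is an equivalence onto one component of $\Omega^m\mathcal F$.

That component is the class of $\Xi(\text{constant loop})$ in $\pi_0\Omega^m\mathcal F=\bar\pi_{m+1}=U$. This class is
$$\nu(u_1+\alpha D\alpha^{-1}u_2).$$
By Lemma 3.2 it vanishes exactly when $\alpha^{-1}g_\phi u^0\in\mathbb Qu^0$. By (1), this means $\alpha=g_\phi$. The homotopy fiber of $\Psi$ is contractible in this case and empty otherwise. $\square$

### 3.5. Selecting one extension

In this subsection homology has coefficients $\mathbb Z_{(\ell)}$ unless stated otherwise. Fix a generator $z_0$ of $H_m(G)$. Let $z_j\in H_m(\Pi)$ be its image under the inclusion of the $j$th factor.

Form $Y_2$ by attaching to $Y_1$, along $x_0$, the mapping cylinder of a map $S^m\to S^m$ of degree $\ell$. This creates a spherical class $y$ with $\ell y=x_0$. The cells of $Y_1$ outside $Y_0$ have dimension at least $m+2$. So Lemma 3.1 gives $\tilde H_i(Y_2)=0$ for $i<m$, and
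$$H_m(Y_2)=\mathbb Z_{(\ell)}\,y\ \oplus\ \bigoplus_{j=1}^{\ell-1}(\mathbb Z/\ell)\,z_j .$$

Put $z=y+\sum_j jz_j$, so that $\ell z=x_0$. Let $A$ be the finite group $H_m(Y_2)/\mathbb Z_{(\ell)}z$. Let $Y_3$ be the homotopy fiber of the map $Y_2\to K(A,m)$ given by the quotient homomorphism. The inclusion of $X$ lifts to $Y_3$. By the Serre exact sequence, $\tilde H_i(Y_3)=0$ for $i<m$, and the image of $H_m(Y_3)$ in $H_m(Y_2)$ is $\mathbb Z_{(\ell)}z$.

The maps $Y_1\to Y_2\leftarrow Y_3$ are isomorphisms on $\pi_1$ and on the rational homology of universal covers. Since the higher homotopy groups of $Z_1$ are rational, obstruction theory shows that they induce equivalences on $\operatorname{map}_*(-,Z_1)$. So Proposition 3.3 also describes extensions from $X$ to $Y_3$.

Let $\beta\in H^m(G;\mathbb Q/\mathbb Z_{(\ell)})$ take the value $1/\ell$ on $z_0$. The invariant class $d$ gives a rational class on $Z_1$. Define $Z$ as the homotopy fiber of
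$$d-\beta\colon\ Z_1\longrightarrow K(\mathbb Q/\mathbb Z_{(\ell)},m).$$
Then $\pi_1Z=G$, and $\pi_iZ$ is rational for $i>m$.

**Proposition 3.4.** *The restriction map $\operatorname{map}_*(Y_3,Z)\to\operatorname{map}_*(X,Z)$ is an equivalence. Some map $Y_3\to Z$ is surjective on $\pi_1$.*

*Proof.* Let $T$ be $X$ or $Y_3$. Since $\tilde H_i(T)=0$ for $i<m$, the space $\operatorname{map}_*(T,K(\mathbb Q/\mathbb Z_{(\ell)},m))$ is homotopy discrete. Hence $\operatorname{map}_*(T,Z)$ is the union of those components of $\operatorname{map}_*(T,Z_1)$ on which $d-\beta$ pulls back to zero.

For $\phi\colon X\to Z_1$, this condition says that $\delta(\phi)\in\mathbb Z_{(\ell)}$. For an extension to $Y_3$ inducing $\theta$, it is tested on $z$, and says that
$$\delta(\phi)/\ell=\beta\Big(\theta_*\sum_j jz_j\Big)\quad\text{in }\mathbb Q/\mathbb Z_{(\ell)}.\tag{4}$$
The right side is zero if $\theta$ is trivial. If $\theta=\alpha p_j$, it equals $j\beta(\alpha_*z_0)$. This is nonzero, and it equals $j/\ell$ when $\alpha$ is inner.

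Fix $\phi$ with $\delta(\phi)\in\mathbb Z_{(\ell)}$. The homotopy fiber over $\phi$ is the union of the spaces $\mathcal E(\phi,\theta)$ for which (4) holds. We apply Proposition 3.3.

- If $\delta(\phi)\equiv0\pmod\ell$, only the trivial $\theta$ satisfies (4). The fiber is contractible.
- If $\delta(\phi)\equiv j\pmod\ell$ with $1\le j\le\ell-1$, the trivial $\theta$ fails (4). The only other nonempty spaces $\mathcal E(\phi,\theta)$ have $\theta=g_\phi p_i$, and (4) selects $i=j$. The fiber is again contractible.

This proves the first claim. For the second, extend the map of degree 1 from Lemma 3.2(a). Its extension induces the surjection $g_\phi p_1$. $\square$

### 3.6. Proof of Theorem B

It remains to replace $Y_3$ by a finite complex. Its fundamental group is finite, and its universal cover has finitely generated homology in each degree. By [Wa] and a mapping cylinder, we may take $Y_3$ to be a CW complex with finite skeleta that contains $X$ as a subcomplex.

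Use homology with local coefficients $\mathbb Q\Pi$, and let $I\subset\mathbb Q\Pi$ be the augmentation ideal. The homology of $(Y_0,X)$ is that of $(B\Pi,*)$, namely $I$ in degree 1. The homology of $(Y_1,Y_0)$ is $I$ in degree $m+2$. So $H_*(Y_3,X)\cong H_*(Y_1,X)$ consists of one copy of $I$ in each of these two degrees. The degrees have opposite parity.

Take $r>\dim X$, so that also $r>m+2$, and let $Y'$ be the $r$-skeleton of $Y_3$. The homology of $(Y',X)$ consists of the two copies of $I$ and a module $Q$ in degree $r$. Its chain complex is finite and free. In the Euler characteristic the two copies of $I$ cancel, so the character of $Q$ is an integer multiple of the regular character. Thus $Q$ is a free $\mathbb Q\Pi$-module.

By the exact sequence of the triple, $H_*(Y_3,Y')$ is $Q$, concentrated in degree $r+1$. By the relative Hurewicz theorem, some basis of $Q$ is represented by elements of $\pi_{r+1}(Y_3,Y')$. Attach the corresponding cells to $Y'$. We obtain a finite complex $Y\supset X$ and an $r$-connected map $Y\to Y_3$ that is a rational homology equivalence on universal covers.

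The groups $H^j(Y_3,Y;\pi_iZ)$, with any twisting, vanish for $j\le r$. When $i>m$ they vanish for all $j$. By obstruction theory, $\operatorname{map}_*(Y_3,Z)\to\operatorname{map}_*(Y,Z)$ is an equivalence.

Let $f\colon X\to Y$ be the inclusion. By Proposition 3.4, $Z$ is $f$-local and some map $Y\to Z$ is surjective on $\pi_1$. This map factors through $L_fY\simeq L_fX$. So $\pi_1L_fX$ surjects onto $G$. Finally, $X$ is $(m-1)$-connected and $m-1=2\ell-5$. $\blacksquare$

## 4. Spheres

The following argument adapts the use of central endomorphisms in the proof that group localizations preserve nilpotency of class two [Li, Ca].

**Proof of Theorem C.** Let $\eta\colon S^n\to Y=L_fS^n$ be the localization, and assume that $G=\pi_1Y$ is perfect. Write $\partial\xi=[\xi,\eta]$ for the Whitehead product with $\eta$.

Let $H=\operatorname{map}(Y,Y)_{\mathrm{id}}$. It is a component of an $f$-local space, so it is $f$-local. Also $H\simeq\operatorname{map}(S^n,Y)_\eta$. By Whitehead's formula, the image of $\mathrm{ev}_*\colon\pi_kH\to\pi_kY$ is $\ker\partial$ for $k\ge2$.

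**Claim.** *If $\xi\in\pi_kY$ with $k\ge2$, and $\partial^2\xi=0$, then $G$ fixes $\xi$.*

The connecting homomorphism of the evaluation fibration $\operatorname{map}(Y,Y)\to Y$ sends $\xi$ to an element
$$\Delta\xi\in\pi_{k-1}(\operatorname{map}_*(Y,Y),\mathrm{id}).$$
Restriction along $\eta$ identifies this group with $\pi_{k+n-1}Y$ and sends $\Delta\xi$ to $\pm\partial\xi$. The restriction of $\Delta\xi$ along a loop $g\colon S^1\to Y$ vanishes exactly when $g\xi=\xi$.

Define
$$\mu\colon\operatorname{map}_*(Y,H)\to\operatorname{map}_*(Y,Y),\qquad\mu(h)(y)=h(y)(y).$$
Since $H$ and $Y$ are local, restriction along $\eta$ identifies $\pi_{k-1}(\mu)$ with $\mathrm{ev}_*\colon\pi_{k+n-1}H\to\pi_{k+n-1}Y$. As $\partial\xi\in\ker\partial$, we get $\Delta\xi=\mu_*h$ for some pointed map $h\colon Y\to\Omega^{k-1}H$.

The target of $h$ has abelian fundamental group and $G$ is perfect. So $h\circ g$ is null for every loop $g$. Thus $\Delta\xi$ restricts to zero along every $g$, which proves the Claim.

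We next show that $G$ fixes $\eta$. Put $w=[\eta,\eta]$. The Jacobi identity gives $3\partial w=0$. If $n$ is odd, then $2w=0$. So $\partial^2\eta=\partial w=0$, and the Claim applies.

If $n$ is even, the Jacobi identity gives $2\partial^2\xi=\pm[w,\xi]$ for all $\xi$ of degree at least 2. Since $2[w,w]=0$, the element $\partial^2w$ is killed by 4 and by 3, and so vanishes. The Claim now shows that $3\eta$, $w$ and $\partial w$ are fixed.

For $g\in G$ put $c=g\eta-\eta$. Then $3c=0$, and $[w,c]=g\,\partial w-\partial w=0$. So $\partial^2c$ is killed by 2 and by 3, and $c$ is fixed by the Claim. It follows that $g\mapsto g\eta-\eta$ is a homomorphism from $G$ to an abelian group. It is zero, since $G$ is perfect.

Thus $g\eta=\eta$ in all cases. Dragging the base point of the identity of $Y$ around $g$ gives a pointed self-map whose restriction along $\eta$ is $g\eta=\eta$. By the universal property, this self-map is pointed homotopic to the identity. It induces conjugation by $g$ on $\pi_1Y$, so $g$ is central. Hence $G$ is abelian and perfect, and therefore trivial.

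For the last assertion, recall that $L_fS^n$ is built from $S^n$ by a transfinite sequence of attachments [Fa]. Their cofibers are wedges of iterated suspensions $\Sigma^iC_f$, $i\ge0$, of the mapping cone of $f$. If $f$ is surjective on $H_1$, these cofibers have trivial $H_1$, and so does $L_fS^n$. $\blacksquare$

**Proof of Corollary D.** The cofiber sequence $S^N\to*\to S^{N+1}$ gives $L_fS^{N+1}\simeq\Sigma L_fS^N$, which is simply connected. Either this space is contractible, or [St, Theorem 1], applied with $N+1$ in place of $N$, identifies it with a localization of $S^{N+1}$ at a set of primes. In both cases
$$H_1(L_fS^N)=H_2(L_fS^{N+1})=0.$$
Now apply Theorem C. $\blacksquare$
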